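\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\cg}{cov.gon}
\DeclareMathOperator{\divi}{div}

\begin{document}

\title{Acylindrical hyperbolicity of birational groups of conic bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A conic fibration of a complex variety $X$ is a rational fibration of $X$ by rational curves. We prove that if $X$ has such a fibration, then the group $\Bir(X)$ is acylindrically hyperbolic if and only if the fibration is not unique. This applies, for instance, to all smooth cubic hypersurfaces of dimension at least $3$. Our proof uses a tree built from the Sarkisov program and a descending chain condition for stabilizers of fibrations. It also shows that every subgroup of $\Bir(X)$ whose action on this tree is of general type has an acylindrically hyperbolic quotient.
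\end{abstract}

\section{Introduction}

An action of a group by isometries on a metric space is called \emph{acylindrical} if, given $\varepsilon>0$, one can find $R$ and $N$ such that no more than $N$ elements move both of two points at distance at least $R$ by at most $\varepsilon$. Groups having a non-elementary acylindrical action on a hyperbolic space are called \emph{acylindrically hyperbolic}. Small cancellation theory applies to these groups and provides them with many normal subgroups; see \cite{DGO,Osi}.

One of the best known examples is the plane Cremona group $\Bir(\PP^2)$ \cite{CL,DGO,Lon}. The hyperbolic space used there comes from the intersection form on a surface, and the construction is specific to dimension $2$. This leads to the following.

\begin{prob}\label{q}
For which complex varieties $X$ is the group $\Bir(X)$ of birational transformations acylindrically hyperbolic?
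\end{prob}

We answer this question for all varieties birational to a conic bundle. By a \emph{conic fibration} of $X$ we mean a dominant rational map $X\dashrightarrow B$ whose general fibre is an irreducible rational curve. We identify it with the subfield $L=\C(B)$ of $\C(X)$. Thus two conic fibrations are distinct when their general fibres are different curves in $X$, even if some element of $\Bir(X)$ takes one to the other. We write $A_L$ for the group of birational transformations that preserve each general fibre.

There is an obvious obstruction. If $L$ is the only conic fibration of $X$, then $A_L$ is normal in $\Bir(X)$, and all its elements have uncountable centralizers. This cannot happen in an acylindrically hyperbolic group. Our main result says that there is no other obstruction.

\begin{thm}\label{main}
Let $X$ be a complex variety that has a conic fibration. Then $\Bir(X)$ is acylindrically hyperbolic if and only if $X$ has at least two distinct conic fibrations.
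\end{thm}

We do not assume that $X$ is rational or rationally connected, that the fibrations have sections, or that any algebraic group acts on $X$. The theorem applies to smooth cubic hypersurfaces of every dimension $n\ge3$, to smooth divisors of bidegree $(2,2)$ in $\PP^2\times\PP^2$, and to $Y\times\PP^2$ for every variety $Y$ (Example \ref{examples}). It also shows that uniqueness of the conic bundle structure, the property studied by Sarkisov in \cite{Sar}, can be read off from the abstract group $\Bir(X)$.

The closest earlier work is that of Blanc, Lamy and Zimmermann \cite{BLZ}, on which we rely heavily. For conic bundles of dimension at least $3$ they constructed homomorphisms from $\Bir(X)$ to free products of elementary abelian $2$-groups. Pulling back the free product gives an action on a tree, but this action has a large kernel. Zikas \cite{Zik} showed that $\Bir(X)$ is a non-trivial free product when $X$ is $\PP^3$ or a smooth cubic threefold, which answers Question \ref{q} in these two cases. His proof uses particular involutions of these threefolds. For the plane over certain non-closed fields, a splitting had been obtained from the complex of Sarkisov links by Lamy and Zimmermann \cite{LZ}.

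We use the relations found in \cite{BLZ} to build a tree that has the conic fibrations themselves among its vertices. In view of the work of Minasyan and Osin \cite{MO}, the problem is then to find a segment with finite stabilizer. We do this without computing any edge group. Preserving a fibration is an algebraic condition on the first derivatives of a map, so Hilbert's basis theorem gives a segment whose stabilizer is minimal. This stabilizer turns out to be the kernel of the action, and a local argument shows that the kernel is trivial.

The argument applies to subgroups of $\Bir(X)$ as well (see Theorem \ref{tree}). In particular it gives the following stronger form of Theorem \ref{main}.

\begin{cor}\label{over}
Let $L$ be a conic fibration of a complex variety $X$ of dimension at least $3$, and let $A_L\le H\le \Bir(X)$. Then $H$ is acylindrically hyperbolic if and only if $H$ does not preserve $L$.
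\end{cor}

Another application concerns normal subgroups. The homomorphisms of \cite{BLZ} send each $A_L$ to an abelian group. We obtain proper quotients in which all these groups embed.

\begin{cor}\label{normal}
Let $X$ be a complex variety of dimension at least $3$ with two distinct conic fibrations.
\begin{itemize}
\item[(a)] $\Bir(X)$ has a non-trivial free normal subgroup, no non-trivial element of which preserves a conic fibration.
\item[(b)] Every non-trivial subnormal subgroup of $\Bir(X)$ is acylindrically hyperbolic. In particular, none is simple.
\item[(c)] $\Bir(X)$ has a non-elementary cobounded acylindrical action on a quasi-tree.
\end{itemize}
\end{cor}

\section{Preliminaries}

All varieties are irreducible and defined over $\C$. Throughout the paper $X$ is a variety of dimension $n$, $K=\C(X)$ and $G=\Bir(X)$. We identify $G$ with $\Aut(K/\C)$ by $f\mapsto (f^{-1})^*$.

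\subsection{Acylindrically hyperbolic groups and trees}

Let a group $H$ act on a hyperbolic space. A loxodromic element $g\in H$ is \emph{WPD} if for every point $x$ and every $\varepsilon>0$ there is $m$ such that only finitely many elements of $H$ move both $x$ and $g^mx$ by at most $\varepsilon$.

\begin{thm}\label{ah}
\begin{itemize}
\item[(a)] \textup{\cite[Theorem 1.2]{Osi}} A group is acylindrically hyperbolic if and only if it is not virtually cyclic and has a loxodromic WPD element for some action on a hyperbolic space.
\item[(b)] \textup{\cite[Corollary 1.5]{Osi}} An infinite normal subgroup of an acylindrically hyperbolic group is acylindrically hyperbolic.
\item[(c)] \textup{\cite[Lemma 6.5, Theorems 5.3 and 8.7]{DGO}} Let $g$ be a loxodromic WPD element. Its centralizer is virtually cyclic. For some $m\ge1$ the normal closure of $g^m$ is free and all its non-trivial elements are loxodromic.
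\item[(d)] \textup{\cite[Theorem 2.24]{DGO}} An acylindrically hyperbolic group has a unique maximal finite normal subgroup.
\end{itemize}
\end{thm}

Now let $H$ act without inversions on a simplicial tree $T$. We use the following standard facts (see \cite{CM}). The action is \emph{of general type} if there are two loxodromic elements whose axes have no common end. Otherwise $H$ fixes a vertex, fixes an end, or preserves a line. For an action of general type, $H$ contains a non-abelian free group and infinitely many loxodromic elements whose axes pairwise have no common end, and the union $T_H$ of all axes is the smallest $H$-invariant subtree. The product of two elliptic elements with disjoint fixed sets is loxodromic, and its axis contains the segment joining these sets. The same holds for two loxodromic elements with disjoint axes.

A \emph{half-tree} of $T_H$ is one of the two components obtained by removing an open edge.

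\begin{lem}\label{half}
Suppose that the action of $H$ on $T$ is of general type.
\begin{itemize}
\item[(a)] Every finite subset of $T_H$ can be moved by an element of $H$ into any given half-tree of $T_H$.
\item[(b)] If two distinct vertices $u,w$ of $T_H$ have trivial common stabilizer, then $H$ contains a loxodromic WPD element.
\end{itemize}
\end{lem}

\begin{proof}
Let $S$ be a half-tree. The edge defining $S$ lies on the axis of some $g\in H$, and we may assume that $g$ translates towards $S$. Any subset of $T_H$ with bounded projection to this axis is moved into $S$ by a large power of $g$. This proves (a). Applying it to an axis having no common end with that of $g$, we see that every half-tree contains an axis.

For (b), choose axes in the two half-trees lying beyond the two ends of $[u,w]$. The product $g$ of the corresponding elements is loxodromic, and its axis contains $[u,w]$. Such an element is WPD by \cite[Corollary 4.3]{MO}. Indeed, let $x$ be on the axis, and let $f$ move $x$ and $g^mx$ by at most $\varepsilon$. Let $I$ be obtained from $[x,g^mx]$ by deleting $\lceil\varepsilon\rceil$ edges at each end. Then $f^{-1}$ maps $I$ into $[x,g^mx]$, and there are finitely many such simplicial maps. For large $m$ the segment $I$ contains a translate of $[u,w]$, so this map determines $f$.
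\end{proof}

\subsection{Conic fibrations}

\begin{defn}
A \emph{conic fibration} of $X$ is a field $L$ with $\C\subset L\subset K$ such that $K$ is the function field of a smooth conic over $L$. We set $A_L=\Aut(K/L)$. For a set $\Omega$ of conic fibrations, let
$$G_\Omega=\{f\in G\mid fL=L \text{ for all } L\in\Omega\}.$$
\end{defn}

If the conic is given by a ternary quadratic form $Q$ and $D$ is the associated quaternion algebra over $L$, then
$$A_L\cong \mathrm{SO}(Q)(L)\cong D^\times/L^\times .$$
Clearly $fA_Lf^{-1}=A_{fL}$. The derivations of $K$ over $L$ form a line $\Der(K/L)$ in the $n$-dimensional $K$-vector space $\Der(K/\C)$. Geometrically, this is the field of tangent lines to the fibres. Since $L$ is algebraically closed in $K$ and the characteristic is $0$, the field $L$ is the common kernel of these derivations. Hence the line determines $L$.

\begin{ex}\label{examples}
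The following varieties have at least two conic fibrations.
\begin{itemize}
\item[(a)] A smooth cubic hypersurface of dimension at least $3$. Projection from a line $\ell\subset X$ is a conic fibration, whose fibre through a general point $x$ spans the plane through $\ell$ and $x$. So distinct lines give distinct fibrations.
\item[(b)] A smooth divisor of bidegree $(2,2)$ in $\PP^2\times\PP^2$, with its two projections.
\item[(c)] The product $Y\times\PP^2$ for any $Y$, as it is birational to $Y\times\PP^1\times\PP^1$.
\end{itemize}
On the other hand, if $Y$ is not uniruled, then $Y\times\PP^1$ has just one rational curve through a very general point, and so has just one conic fibration.
\end{ex}

\begin{lem}\label{obstruction}
If $A_L\le H\le G$ and $H$ preserves $L$, then $H$ is not acylindrically hyperbolic.
\end{lem}

\begin{proof}
Every element of $D$ lies in a two-dimensional commutative $L$-subalgebra $E$, and $E^\times/L^\times$ is uncountable. So all centralizers in $A_L$ are uncountable, and $A_L$ is not acylindrically hyperbolic by Theorem \ref{ah}(a),(c). As $A_L$ is an infinite normal subgroup of $H$, Theorem \ref{ah}(b) applies.
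\end{proof}

\subsection{Stabilizers of families of fibrations}

The two lemmas of this section will replace the computation of stabilizers in the tree.

\begin{lem}\label{noether}
Every set $\Omega$ of conic fibrations has a finite subset $\Omega_0$ with $G_{\Omega_0}=G_\Omega$. Consequently, for every $H\le G$, the subgroups of the form $H\cap G_\Omega$ satisfy the descending chain condition.
\end{lem}

\begin{proof}
Fix a basis $\partial_1,\dots,\partial_n$ of $\Der(K/\C)$. For $f\in G$ write $f\partial_if^{-1}=\sum_j m_{ji}(f)\partial_j$. Consider the polynomial ring
$$\Lambda=(K\otimes_\C K)[z_{ji}\mid 1\le i,j\le n].$$
It is a localization of a finitely generated $\C$-algebra, hence Noetherian. Each $f\in G$ defines a ring homomorphism $e_f\colon\Lambda\to K$ by $e_f(a\otimes b)=af(b)$ and $e_f(z_{ji})=m_{ji}(f)$.

Let $\xi=\sum c_i\partial_i$ span $\Der(K/L)$. Then $\Der(K/fL)$ is spanned by
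$$f\xi f^{-1}=\sum_{i,j} f(c_i)m_{ji}(f)\partial_j .$$
Hence $fL=L$ if and only if $e_f$ vanishes on the ideal $I_L$ generated by the elements
$$\sum_i\big((c_l\otimes c_i)z_{ji}-(c_j\otimes c_i)z_{li}\big),\qquad 1\le j,l\le n.$$
Choose a finite $\Omega_0\subset\Omega$ with $\sum_{L\in\Omega_0}I_L=\sum_{L\in\Omega}I_L$. This proves the first claim.

Given a descending chain $H\cap G_{\Omega_i}$, $i\ge 1$, apply the first claim to $\Omega=\bigcup_{i\ge1}\Omega_i$. If $\Omega_0\subset\Omega_1\cup\dots\cup\Omega_k$, then the chain is constant from the $k$-th term on.
\end{proof}

\begin{lem}\label{separate}
Let $L\ne L'$ be conic fibrations. If $f\in G$ preserves $aL'$ for every $a\in A_L$, then $f=1$.
\end{lem}

\begin{proof}
We may assume that $X=\{Q=0\}\subset\PP^2\times U$, where $U$ is smooth and affine, $\C(U)=L$, and $Q$ is a ternary form over $\mathcal O(U)$ that is non-degenerate at every point. Let $\pi\colon X\to U$ be the projection. The fibration $L'$ defines a field of tangent lines $\lambda$ on a dense open set $V\subset X$. Since $L\neq L'$, we may shrink $V$ so that $d\pi(\lambda_z)\ne0$ for all $z\in V$.

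Suppose that $f\ne1$. Choose $x\in V$ such that $f$ is a local isomorphism at $x$ and $y=f(x)$ belongs to $V\setminus\{x\}$.

The $3\times3$ matrices over $\mathcal O(U)$ that are skew with respect to $Q$ form a free module of rank $3$. Each such matrix $M$ defines a vector field $M^\sharp$ on $X$ tangent to the fibres of $\pi$, and every regular vector field on a single fibre is obtained in this way. Choose $M$ with $M^\sharp(x)\ne0$ and $M^\sharp(y)=0$. If $\pi(x)=\pi(y)$, this is possible because the fibre is $\PP^1$. Otherwise we arrange the first condition and multiply by a function vanishing at $\pi(y)$ but not at $\pi(x)$. Next choose $\rho\in\mathcal O(U)$ vanishing at $\pi(x)$ and at $\pi(y)$, such that $d(\rho\circ\pi)$ is non-zero on $\lambda_x$.

The Cayley transform $a=(1+\rho M)(1-\rho M)^{-1}$ belongs to $A_L$. It is an automorphism over a neighbourhood of $\{\rho=0\}$, and $a\equiv1+2\rho M$ modulo $\rho^2$. So $a$ fixes each point $z$ with $\rho(\pi(z))=0$, and at such a point
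$$da_z(\eta)=\eta+2\,d(\rho\circ\pi)_z(\eta)\,M^\sharp(z).$$
Thus $da_y$ is the identity. On the other hand $da_x(\lambda_x)\neq\lambda_x$, since $M^\sharp(x)$ is tangent to the fibre of $\pi$ and $\lambda_x$ is not.

As $f$ preserves $L'$ and $aL'$, we have $df_x(\lambda_x)=\lambda_y$ and $df_x(da_x\lambda_x)=da_y\lambda_y=\lambda_y$. This contradicts the injectivity of $df_x$.
\end{proof}

\subsection{Sarkisov links}\label{links}

In this section $n\ge3$ and $X$ has a conic fibration. We follow the terminology of \cite[Sections 3 and 4]{BLZ}. Mori fibre spaces $Y/B$ are projective, $\mathbb Q$-factorial and terminal. We call $Y/B$ a \emph{conic bundle} if $\dim B=n-1$. A \emph{marking} of $Y/B$ is a birational map $Y\dashrightarrow X$. A marked conic bundle defines the conic fibration $\C(B)\subset K$.

A Sarkisov link $Y_1/B_1\dashrightarrow Y_2/B_2$ takes place over a \emph{base} $B_0$, onto which $B_1$ and $B_2$ map with connected fibres. There are four types of links. For type II we have $B_1=B_2=B_0$, and the link has the form
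$$Y_1\longleftarrow Z_1\dashrightarrow Z_2\longrightarrow Y_2 .$$
Here $Z_1,Z_2$ are terminal, the middle map is an isomorphism in codimension one, and the outer maps are divisorial contractions of two different prime divisors. For each of the other types, either the link or its inverse contracts no divisor. An \emph{elementary relation} is a cycle of links arising from a rank $3$ fibration. It also has a base, onto which the bases of all its links map.

We call a link \emph{vertical} if its base has dimension $n-1$. Such a link joins conic bundles defining the same conic fibration. For a vertical link of type II, both contracted divisors dominate one prime divisor $\Gamma\subset B_0$, and we say that the link is \emph{along} $\Gamma$. The \emph{covering gonality} $\cg(\Gamma)$ is the least $c$ such that a general point of $\Gamma$ lies on an irreducible curve in $\Gamma$ of gonality at most $c$. It is a birational invariant, and equals $1$ exactly when $\Gamma$ is uniruled.

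\begin{defn}
Let $\cX$ be the $2$-complex whose vertices are the isomorphism classes of marked Mori fibre spaces, whose edges are the Sarkisov links compatible with the markings, and whose $2$-cells are the elementary relations. The group $G$ acts on $\cX$ by changing the markings. Given an integer $d$, an edge is \emph{large} if it is a vertical link of type II along a divisor $\Gamma$ with $\cg(\Gamma)>d$.
\end{defn}

\begin{thm}\label{sarkisov}
There is $d\geq1$, depending only on $X$, such that the following hold.
\begin{itemize}
\item[(a)] Every conic fibration of $X$ is defined by a marked conic bundle.
\item[(b)] The complex $\cX$ is connected and simply connected.
\item[(c)] Every elementary relation containing a large edge has a base of dimension $n-1$.
\item[(d)] Every closed edge path in $\cX$ contains an even number of large edges.
\item[(e)] Let $Y/B$ be a marked conic bundle defining $L$. Every element of $A_L$, viewed as a map $Y\dashrightarrow Y$, is a composition of isomorphisms and vertical links over $B$. In particular, all the bases that occur have birational morphisms to $B$.
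\end{itemize}
\end{thm}

None of this is new. Part (a) is obtained by resolving the fibration and running the minimal model program over its base \cite[Corollary 1.3.3]{BCHM}. Part (b) is \cite[Theorem 4.28]{BLZ}, which builds on \cite{HM13,Kal}, and (c) is \cite[Proposition 5.3]{BLZ}. Part (d) follows from \cite[Theorem D]{BLZ}: compose the groupoid homomorphism given there with the map to $\Z/2$ that sends the generator indexed by $(Y/B,\Gamma)$ to $1$ exactly when $\cg(\Gamma)>d$. Both (c) and (d) hold for all sufficiently large $d$. Part (e) is the relative Sarkisov program for conic bundles \cite[Section 3]{BLZ}; see also \cite{Liu}. We fix $d$ from now on.

We will also need two known facts about covering gonality.

\begin{lem}\label{gon}
\begin{itemize}
\item[(a)] If $B$ is the base of a conic bundle and $B'\to B$ is a birational morphism of normal projective varieties, then every exceptional divisor is uniruled.
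\item[(b)] Let $A$ be a very ample divisor on a smooth projective variety $W$ of dimension at least $2$. For all large $m$, every smooth member of $|mA|$ has covering gonality greater than $d$.
\end{itemize}
\end{lem}

\begin{proof}
(a) The variety $B$ underlies a klt pair \cite[Section 3]{BLZ}, so the fibres of $B'\to B$ are rationally chain connected by \cite{HM07}. Hence a general point of an exceptional divisor lies on a contracted rational curve. This curve lies in the exceptional locus, and therefore in that divisor.

(b) By \cite[Theorem 1.10]{BDELU}, a smooth projective variety whose canonical bundle is $p$-very ample has covering gonality at least $p+2$. Fix $m_0$ such that $K_W+m_0A$ is base point free. By adjunction, the canonical bundle of a smooth member of $|mA|$ is $(m-m_0)$-very ample.
\end{proof}

\section{Proof of the main result}

All the results stated in the introduction will be derived from the following theorem in Section \ref{apps}.

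\begin{thm}\label{tree}
Let $X$ be a variety of dimension at least $3$ that has a conic fibration. Then $G=\Bir(X)$ acts without inversions on a simplicial tree $T$ with the following properties.
\begin{itemize}
\item[(a)] One of the two classes of the bipartition of $T$ is, as a $G$-set, the set of conic fibrations of $X$.
\item[(b)] Suppose that the action of $H\le G$ is of general type, and let $N$ be the kernel of the action of $H$ on $T_H$. Then $H/N$ has a loxodromic WPD element on $T_H$, and is acylindrically hyperbolic.
\item[(c)] If $H$ contains $A_L$ and does not preserve $L$, then the action of $H$ is of general type and $N=1$.
\end{itemize}
\end{thm}

\subsection{Outline of the proof}

\textbf{Step 1:} We construct the tree, together with enough elements to make the action non-trivial. This is the only part of the proof that uses the Sarkisov program.

\begin{prop}\label{prop}
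Under the assumptions of Theorem \ref{tree}, the group $G$ acts without inversions on a tree $T$ satisfying \textup{(a)}, in such a way that for every conic fibration $L$ some element of $A_L$ has $L$ as its only fixed point in $T$.
\end{prop}

\noindent\textbf{Step 2:} We control the stabilizers in this tree by Lemmas \ref{noether} and \ref{separate}. We carry out this step first.

\begin{proof}[Proof of Theorem \ref{tree}, assuming Proposition \ref{prop}]
(b) Let $\Omega$ be the set of conic fibrations lying in $T_H$. Since $T_H$ is a union of lines, it is the convex hull of $\Omega$. Thus $N=H\cap G_\Omega$. By Lemma \ref{noether} we can choose distinct $u,w\in\Omega$ such that $P=H\cap G_{\{u,w\}}$ is minimal among all subgroups of this form.

Consider the half-tree $S=\{z\in T_H\mid w\in[u,z]\}$. If $z\in S\cap\Omega$, then every element fixing $u$ and $z$ fixes $w$, so $H\cap G_{\{u,z\}}\le P$. By minimality these groups are equal. Hence $P$ fixes $S\cap\Omega$ pointwise.

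By Lemma \ref{noether} again, $G_\Omega=G_{\Omega_0}$ for a finite $\Omega_0\subset\Omega$. By Lemma \ref{half}(a) there is $h\in H$ with $h\Omega_0\subset S$. As $\Omega$ is $H$-invariant,
$$P\le G_{h\Omega_0}=hG_{\Omega}h^{-1}=G_\Omega .$$
So $P=N$, that is, $u$ and $w$ have trivial common stabilizer in $H/N$. By Lemma \ref{half}(b), $H/N$ contains a loxodromic WPD element. It also contains a non-abelian free group, so it is acylindrically hyperbolic by Theorem \ref{ah}(a).

(c) Choose $h\in H$ with $L'=hL\ne L$, and let $j\in A_L$ have $L$ as its only fixed point. Then $H$ fixes no vertex. It fixes no end either, because an elliptic element fixing an end fixes a ray. The only fixed point of $j'=hjh^{-1}$ is $L'$, so $jj'$ is loxodromic and its axis contains $L$ and $L'$.

Suppose that $H$ preserves a line. This line is the axis of $jj'$, so it contains $L$ and the orbit $A_LL'$. A subgroup of index at most $2$ in $A_L$ fixes the line pointwise, and is trivial by Lemma \ref{separate}. This is impossible, as $A_L$ is infinite. Thus the action is of general type. Finally, $T_H$ contains $A_LL'$, so $N=1$ by Lemma \ref{separate}.
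\end{proof}

It remains to prove Proposition \ref{prop}.

\subsection{The tree}

We cover $\cX$ by two $G$-invariant subcomplexes. Let $\cX_s$ consist of all vertices, all edges that are not large, and all $2$-cells with no large edge. Let $\cX_v$ consist of the marked conic bundles, the vertical edges, and the $2$-cells all of whose edges are vertical. Large edges are vertical by definition. By Theorem \ref{sarkisov}(c), a $2$-cell containing a large edge has only vertical edges. Therefore
$$\cX=\cX_s\cup\cX_v .$$

\begin{defn}
A \emph{chamber} is a connected component of $\cX_s$, and a \emph{block} is a connected component of $\cX_v$. Let $T$ be the bipartite graph whose vertices are the chambers and the blocks, with one edge for each component of $\cX_s\cap\cX_v$, joining the chamber and the block that contain it.
\end{defn}

The group $G$ acts on $T$ preserving the bipartition, hence without inversions.

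\begin{lem}\label{istree}
The graph $T$ is a tree.
\end{lem}

\begin{proof}
By Theorem \ref{sarkisov}(b), the Mayer--Vietoris sequence gives an exact sequence
$$0\to H_0(\cX_s\cap\cX_v)\to H_0(\cX_s)\oplus H_0(\cX_v)\to\Z\to0 .$$
The first non-trivial map is the boundary map of the cellular chain complex of $T$. Thus $T$ is connected and has no cycles.
\end{proof}

For $f\in G$, take a vertex $v$ of $\cX$ and an edge path from $v$ to $fv$, and let $\epsilon(f)\in\Z/2$ be the parity of the number of large edges on it. By Theorem \ref{sarkisov}(d) this does not depend on the path. It does not depend on $v$ either, because a path from $v'$ to $v$ and its image under $f$ have the same number of large edges. We call $f$ \emph{odd} if $\epsilon(f)=1$.

\begin{lem}\label{fix}
An odd element fixes at most one point of $T$.
\end{lem}

\begin{proof}
If $f$ preserves a chamber, then some vertex $v$ is joined to $fv$ in $\cX_s$, so $\epsilon(f)=0$. The fixed set of an odd element is thus a subtree containing no chamber. Such a subtree is empty or is a single block.
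\end{proof}

\subsection{Constructing an odd element}

Fix a conic fibration $L$ and a marked conic bundle $Y/B$ defining it. Write $A_L=D^\times/L^\times$, and let $\Nrd\colon D^\times\to L^\times$ be the reduced norm. For a prime divisor $\Gamma\subset B$, let $\nu_\Gamma$ be the corresponding valuation of $L$. Call $\Gamma$ \emph{good} if $Y\to B$ is smooth over the generic point of $\Gamma$.

The next two lemmas are versions of computations in \cite[Section 6]{BLZ}. We include proofs because we need them for an arbitrary conic bundle and an arbitrary $d$.

\begin{lem}\label{parity}
If $a\in A_L$ is represented by $q\in D^\times$, then
$$\epsilon(a)=\sum_\Gamma\nu_\Gamma(\Nrd q)\pmod 2,$$
where the sum is over the good prime divisors $\Gamma\subset B$ with $\cg(\Gamma)>d$.
\end{lem}

\begin{proof}
Decompose $a$ as in Theorem \ref{sarkisov}(e), with intermediate conic bundles $Y_i/B_i$. Then $\epsilon(a)$ is the parity of the number of large links in this decomposition. Every prime divisor of $B$ has a strict transform on each $B_i$, which we denote by the same letter. By Lemma \ref{gon}(a), each large link is along such a divisor. It therefore suffices to fix $\Gamma\subset B$ and prove the following: the number of links along $\Gamma$ is zero if $\Gamma$ is not good, and is congruent to $\nu_\Gamma(\Nrd q)$ modulo $2$ if $\Gamma$ is good.

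Let $\mathcal Y_i$ be the base change of $Y_i\to B_i$ to the discrete valuation ring $\mathcal O_{B,\Gamma}$. Terminal varieties are smooth in codimension $2$, so $\mathcal Y_i$ is a regular surface. Its closed fibre is irreducible. Indeed, the relative Picard number of $Y_i/B_i$ is $1$, so a prime divisor that does not dominate $B_i$ is numerically trivial over $B_i$ and contains every fibre it meets.

If the map $\mathcal Y_i\dashrightarrow\mathcal Y_{i+1}$ takes the closed fibre birationally to the closed fibre, it is an isomorphism by Zariski's main theorem. Otherwise both the link and its inverse contract a divisor lying over $\Gamma$. This happens exactly when the link is of type II along $\Gamma$.

Consider such a link. The two terminal varieties in its diagram have the same base change $\mathcal Z$, which is a regular surface. Each of the maps $\mathcal Z\to\mathcal Y_i$ and $\mathcal Z\to\mathcal Y_{i+1}$ has an irreducible exceptional curve, so it is the blow-up of a closed point. Extend scalars to the completed strict henselization $R\cong\overline{\C(\Gamma)}[[t]]$ of $\mathcal O_{B,\Gamma}$. Over the fraction field $F$ of $R$, the generic fibre becomes $\PP^1_F$. Both maps become blow-ups of finitely many distinct points. The exceptional curves of the second map are the strict transforms of the components of the closed fibre $C$ of $\mathcal Y_{i,R}$. Hence these strict transforms are $(-1)$-curves.

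If $C$ were reducible, its components would have negative self-intersection, and the strict transform of a component through a blown-up point would have self-intersection at most $-2$. So $C$ is irreducible. It is reduced because $\mathcal Y_{i,R}$ has a section. Since $C^2=0$, exactly one point is blown up, and it is a smooth point of $C$. Thus $C$ is isomorphic to its strict transform, and $\mathcal Y_{i,R}\cong\PP^1_R$. By symmetry $\mathcal Y_{i+1,R}\cong\PP^1_R$, and in suitable coordinates the link is the elementary transformation $x\mapsto x/t$.

In particular, a link along $\Gamma$ can only join two smooth models. If $\Gamma$ is not good, there is no such link. If $\Gamma$ is good, we identify every $\mathcal Y_{i,R}$ with $\PP^1_R$, using the same identification for the first and the last. Each step is then an element of $\mathrm{PGL}_2(F)$, and its determinant has odd valuation exactly when the step is a link along $\Gamma$. The composition is $a$, whose determinant is $\Nrd q$ modulo squares. The claim follows.
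\end{proof}

\begin{lem}\label{odd}
The group $A_L$ contains an odd element.
\end{lem}

\begin{proof}
The algebra $D$ contains a quadratic field extension $E$ of $L$. This is clear if $D$ is a division algebra, and if $D$ is split, then it contains every quadratic extension. On $E$ the reduced norm is the field norm. Let $W$ be a smooth projective model of $E$ with a morphism $p\colon W\to B$, and let $A$ be a very ample divisor on $W$. Take $m$ large and a general member $\Gamma'\in|2mA|$. Since $\dim W=n-1\ge2$, the divisor $\Gamma'$ is smooth and irreducible. By Lemma \ref{gon}(b), $\cg(\Gamma')>d$.

Let $U\subset B$ be a dense open set over which $p$ is finite \'etale and $Y\to B$ is smooth. Let $\iota$ be the covering involution of $p^{-1}(U)$. The pairs $(b,\Delta)$ with $\Delta\in|2mA|$ and $b\in \Delta\cap p^{-1}(U)$ form an irreducible variety dominating $|2mA|$. The condition $\iota(b)\notin\Delta$ defines an open subset of it, which is non-empty because $2mA$ is very ample. So our general member $\Gamma'$ meets $p^{-1}(U)$ and is not $\iota$-invariant. Hence $p$ maps $\Gamma'$ birationally onto a good prime divisor $\Gamma\subset B$, and $\cg(\Gamma)>d$.

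Choose $q\in E^\times$ with $\divi(q)=\Gamma'-2mA$. Then
$$\divi(\Nrd q)=p_*\divi(q)=\Gamma-2m\,p_*A .$$
Thus $\Gamma$ is the only prime divisor of $B$ along which $\Nrd q$ has odd valuation. By Lemma \ref{parity}, the class of $q$ is odd.
\end{proof}

\subsection{Proof of Proposition \ref{prop}}

Let $T$ be the tree from Lemma \ref{istree}. All the conic bundles in a block define the same conic fibration. This gives a $G$-equivariant map from blocks to conic fibrations, which is surjective by Theorem \ref{sarkisov}(a).

Let $L$ be a conic fibration. By Theorem \ref{sarkisov}(e), the group $A_L$ fixes every block that is mapped to $L$. By Lemma \ref{odd} it contains an odd element $j$, and by Lemma \ref{fix} this element fixes at most one point of $T$. So exactly one block is mapped to $L$, and it is the only fixed point of $j$. We may therefore identify the blocks with the conic fibrations, and the proposition follows. \qed

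\subsection{Applications of Theorem \ref{tree}}\label{apps}

\begin{proof}[Proof of Corollary \ref{over}]
If $H$ preserves $L$, apply Lemma \ref{obstruction}. If it does not, apply parts (b) and (c) of Theorem \ref{tree}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $X$ has only one conic fibration, then $G$ preserves it, and $G$ is not acylindrically hyperbolic by Lemma \ref{obstruction}.

Suppose that $L\ne L'$ are two conic fibrations. Then $n\ge2$. If $n=2$, the surface $X$ is rational, since a ruled surface over a curve of positive genus has only one ruling. In this case the result is known \cite{CL,DGO,Lon}. If $n\ge3$, then by Proposition \ref{prop} some element of $A_{L'}$ does not preserve $L$. So Corollary \ref{over} applies to $H=G$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{normal}]
As we have just seen, $G$ satisfies the assumptions of Theorem \ref{tree}(c). So it acts faithfully on $T_G$ with a loxodromic WPD element. Theorem \ref{ah}(c) gives a non-trivial free normal subgroup whose non-trivial elements are loxodromic. These elements fix no vertex of $T$, and hence preserve no conic fibration. This proves (a).

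The fixed set of a finite normal subgroup of $G$ is a non-empty invariant subtree, so it contains $T_G$. Thus $G$ has no non-trivial finite normal subgroups. Now let $H$ be any acylindrically hyperbolic group with this property, and let $1\ne H'\lhd H$. Then $H'$ is infinite, so it is acylindrically hyperbolic by Theorem \ref{ah}(b). Its maximal finite normal subgroup is characteristic, hence normal in $H$, hence trivial. By induction, every non-trivial subnormal subgroup of $G$ is acylindrically hyperbolic. Such a group has a non-trivial free normal subgroup by Theorem \ref{ah}(c), so it is not simple. This proves (b).

Part (c) holds for every acylindrically hyperbolic group, by a theorem of Balasubramanya \cite{Bal}.
\end{proof}

Finally, Theorem \ref{tree} gives information about much smaller subgroups, including finitely generated ones.

\begin{cor}
Let $n\geq3$, and suppose that $H\le G$ contains an odd element preserving a conic fibration $L$. Then $H$ preserves $L$, or maps onto the infinite dihedral group, or has an acylindrically hyperbolic quotient.
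\end{cor}

\begin{proof}
By Lemma \ref{fix}, the odd element has $L$ as its only fixed point, and so it fixes no end. Suppose that $H$ does not preserve $L$. Then $H$ fixes no vertex and no end. If $H$ preserves a line, its image in the automorphism group of that line is infinite and contains a reflection, so it is infinite dihedral. Otherwise the action is of general type, and Theorem \ref{tree}(b) applies.
\end{proof}

\end{document}
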